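\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\phi{\varphi}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\RR{{\mathbb R}}
\newcommand\cG{{\mathcal G}}
\newcommand\floor[1]{\lfloor #1 \rfloor}
\newcommand\av[1]{\bigl\langle #1 \bigr\rangle}
\newcommand\hQ{\widehat Q}
\newcommand\hM{\widehat M}

\begin{document}
\title{The Karmarkar--Karp differencing method via a differential equation with a unique solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The largest differencing method for number partitioning repeatedly replaces
the two largest numbers of a list by their difference. Let $\Delta_n$ be the
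number left at the end, starting from $n$ independent uniform numbers in
$[0,1]$. Yakir showed that $\E\Delta_n=n^{-\Theta(\ln n)}$, and Boettcher and
Mertens conjectured that the constant in the exponent is $1/(2\ln2)$. We prove
this conjecture. In fact we find the next two terms of the exponent as well,
which determines both the mean and the typical value of $\Delta_n$ up to a
factor $n^{o(1)}$.

The proof uses the approach of Riordan and Warnke to convergence of random
processes. We show that every subsequential limit of typical runs solves a
certain Hamilton--Jacobi equation, and that this equation has only one solution.
\end{abstract}

\section{Introduction}
The \emph{number partitioning problem} asks for a division of $n$ positive
numbers into two classes whose sums are as close as possible. The difference of
the two sums is called the \emph{discrepancy}. For independent uniform numbers
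in $[0,1]$, Karmarkar, Karp, Lueker and Odlyzko~\cite{KKLO} showed that the
smallest discrepancy is typically of order $\sqrt n\,2^{-n}$. No efficient
algorithm is known to come close to this, and the gap has become a standard
example in the study of average-case hardness, see e.g.~\cite{GK}.

The benchmark for efficient algorithms is the \emph{largest differencing
method}, introduced by Karmarkar and Karp~\cite{KK} in 1982. In each step it
removes the two largest numbers from the list and inserts their difference,
thereby committing them to opposite classes. The last remaining number is the
discrepancy of the resulting partition; for $n$ independent uniform inputs we
denote it by $\Delta_n$. Karmarkar and Karp proved a bound of the form
$n^{-c\ln n}$ for a modified algorithm, designed to keep the numbers independent,
and conjectured such a bound for $\Delta_n$ itself. In 1996 Yakir~\cite{Yakir}
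confirmed this by showing that
\[
 n^{-c_1\ln n}\le \E\Delta_n\le n^{-c_2\ln n}
\]
for some constants $c_1,c_2>0$.

Yakir's theorem leaves open whether there is a single correct constant, and what
it is. Boettcher and Mertens~\cite{BM} studied this question non-rigorously.
They replaced the algorithm by a deterministic rate equation, approximated this
in turn by the recursion $a_n=a_{n-1}+a_{\floor{n/2}}$, and arrived at the
conjecture
\begin{equation}\label{eq:conj}
 \frac{-\ln\E\Delta_n}{\ln^2 n}\to\frac1{2\ln 2}.
\end{equation}
They also observed that the convergence is too slow for the limit to be read off
from direct simulations. To our knowledge, Yakir's bounds have remained the best
rigorous result.

\subsection{Main result}
We prove~\eqref{eq:conj} in a sharper form. Let $\gamma=0.577\ldots$ be Euler's
constant, and set
\[
 F(n)=\frac{\ln^2 n}{2\ln2}-\frac{\ln n\,\ln\ln n}{\ln 2},
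 \qquad
 c_*=\frac32+\frac{1+\gamma+\ln\ln2}{\ln2}=3.246\ldots.
\]
\begin{theorem}\label{thm:main}
As $n\to\infty$ we have
\[
 -\ln\E\Delta_n=F(n)+(c_*+o(1))\ln n .
\]
Moreover, $(-\ln\Delta_n-F(n))/\ln n$ converges in probability to $c_*$.
\end{theorem}
\begin{remark}
The recursion of Boettcher and Mertens suggests the value $1/(na_n)$ for
$\E\Delta_n$. The expansion of $\ln(na_n)$, see~\cite{BM,dB}, is the one above
with $\gamma$ omitted. So this recursion gives the first two terms correctly,
but the algorithm does better than it predicts, by a factor $n^{\gamma/\ln2+o(1)}$.
\end{remark}

The method comes from the work of Riordan and Warnke~\cite{RW} on Achlioptas
processes. They use martingale estimates to define a set of typical runs, take
a convergent subsequence of an arbitrary sequence of such runs, and show
deterministically that the limit solves a differential equation. If the solution
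is unique then the process converges, and one never has to follow the growth of
errors along a prescribed trajectory. This feature matters here. The list is
halved about $\log_2n$ times, the map describing one halving is not order
preserving, and the limiting profile has corners.

Two further ideas are borrowed. We use Yakir's description of the list by
exponential spacings~\cite{Yakir}. To identify the limit we adapt the argument of
De Lellis, Otto and Westdickenberg~\cite{DOW} by which a single entropy
inequality implies the viscosity solution property; that one entropy suffices
was first shown by Panov~\cite{Panov}. The main new ingredient is an entropy
inequality for the differencing method, Lemma~\ref{lem:step}.

Section~\ref{sec:def} describes the process and the equation associated to it.
In Section~\ref{sec:proof} we first deduce Theorem~\ref{thm:main} from three
lemmas, and then prove these.

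\section{Preliminaries and notation}\label{sec:def}
Throughout, $n$ is large. The letters $c,C$ denote positive constants which may
change from line to line and may depend on parameters that have been fixed.
Dependence on a small parameter $\eps$ is always indicated.

\subsection{Exponential spacings}\label{sec:rates}
Let $y_1<\dots<y_{n+1}$ be the first points of a Poisson process of rate $1$.
The ratios $y_i/y_{n+1}$, $i\le n$, are uniform order statistics independent of
$y_{n+1}$. So we may run the algorithm on $y_1,\dots,y_n$; its output is then
$y_{n+1}\Delta_n$.

When $m$ numbers remain, write them as $y_1<\dots<y_m$ and put $y_0=0$. We attach
a \emph{rate} $\lambda_i$ to each interval $(y_{i-1},y_i]$, and regard the rates
as a step function $\lambda(y)$. Initially all rates are $1$. In \emph{step $m$},
for $m=n,n-1,\dots,2$, we set $\mu_m=\lambda_m$, replace $y_{m-1}$ and $y_m$ by
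$\xi_m=y_m-y_{m-1}$, and replace $\lambda(y)$ by
\begin{equation}\label{eq:update}
 \lambda(y)1_{\{y\le y_{m-2}\}}+\mu_m1_{\{y\le\xi_m\}} .
\end{equation}
Yakir observed that, given the positions in the list at which the insertions so
far were made, the spacings $y_i-y_{i-1}$ are independent exponential variables
with rates $\lambda_i$. This follows by induction, comparing what is left of
$\xi_m$ with the first $m-2$ spacings in turn. Indeed, the minimum of two
independent exponential variables has the sum of their rates, and given which is
smaller, the excess of the other is independent of the minimum and has its
original law. In particular the output is conditionally exponential with rate
$\mu_2$, so
\begin{equation}\label{eq:output}
 \E\Delta_n=\frac{\E(1/\mu_2)}{n+1}
 \quad\text{and}\quad
 -\ln\Delta_n=\ln\mu_2+\ln n+O_{\mathrm p}(1).
\end{equation}

The same induction applies, and gives the same law for the rates, if we insert
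$\xi_m=W_m/\mu_m$ instead, where the $W_m$ are new independent exponential
variables of mean $1$. From now on we work with this version of the process.

Let $z_m$ be the value of $y_{m-2}$ at the start of step $m$; it decreases as the
process runs. Call step $m$ an \emph{overshoot} if $\xi_m>z_m$. By~\eqref{eq:update},
after step $m\ge3$ the function $\lambda$ agrees on $(0,z_m]$ with
\[
 H_m(y)=1+\sum_{j\ge m}\mu_j1_{\{\xi_j\ge y\}}.
\]
Hence $\mu_{m-1}=\mu_m$ after an overshoot, and $\mu_{m-1}=H_m(z_m)$ otherwise.
In both cases
\begin{equation}\label{eq:mono}
 1\le\mu_m\le\mu_{m-1}\le H_m(z_m).
\end{equation}
Note also that all numbers deleted up to and including step $m$ exceed $z_m$.

\subsection{An associated differential equation}\label{sec:pde}
Let $\tau_*=1/\ln2$. Our equation is
\begin{equation}\label{eq:HJ}
 \phi_\tau+\ln(-\phi_\theta)=0,\qquad 0<\tau<\tau_*,\quad\theta>0.
\end{equation}
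Consider functions $\phi:[0,\tau_*)\times(0,\infty)\to\RR$ that are
non-increasing and left-continuous in $\theta$, and for which
$\tau\mapsto\phi(\tau,\cdot)$ is continuous into $L^1_{\mathrm{loc}}$. These are
upper semicontinuous, as one sees by averaging over a short interval to the left
of $\theta$. We call such a function a \emph{solution} if the following hold.
\begin{enumerate}
\item[(S1)] $\phi(0,\theta)=\floor{\log_2(1/\theta)}$ and
$\phi(\tau,\theta/2)=\phi(\tau,\theta)+1-\tau\ln2$.
\item[(S2)] For each constant $p>0$ we have $\phi_\tau-\phi_\theta/p\ge1-\ln p$
in the sense of distributions on $\{\tau>0\}$.
\item[(S3)] If $\psi$ is smooth and $\phi-\psi$ has a local maximum at a point
where $\tau>0$ and $\psi_\theta<0$, then $\psi_\tau+\ln(-\psi_\theta)\le0$ at that point.
\end{enumerate}

\begin{lemma}\label{lem:unique}
There is exactly one solution. For $\tau>0$ it is given by
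\[
 \Phi(\tau,\theta)=\max_{j\in\mathbb Z:\,2^{-j}>\theta}
 \Bigl(j+\tau\ln\frac{e(2^{-j}-\theta)}{\tau}\Bigr).
\]
\end{lemma}
\begin{proof}
Locally $\Phi$ is a maximum of finitely many classical solutions
of~\eqref{eq:HJ}, which gives (S2) and (S3). The formula gives (S1), the initial
values being attained in $L^1_{\mathrm{loc}}$.

Let $\phi$ and $\tilde\phi$ be solutions. Fix $\tau_1<\tau_*$ and a small
$\eta>0$, and then a much smaller $\tau_0>0$. Let $\psi(\tau,\theta)$ be the average
of $\tilde\phi(\tau+t,s\theta)$ against a smooth probability density, symmetric in
$t$, on $|t|<\tau_0/2$, $1-2\eta<s<1-\eta$. On $[\tau_0,\tau_1]$ this function is
smooth and obeys the second identity in (S1). By (S2),
$\psi_\tau-\psi_\theta/p\ge1-\ln p-3\eta$ for all $p>0$. Letting $p\to0$ shows
that $\psi_\theta<0$, and then $p=-\psi_\theta$ gives
$\psi_\tau+\ln(-\psi_\theta)\ge-3\eta$.

The function $\phi-\psi-4\eta\tau-\eta/(\tau_1-\tau)$ is upper semicontinuous,
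periodic in $\ln\theta$, and tends to $-\infty$ as $\tau\uparrow\tau_1$. By (S3)
its maximum over $[\tau_0,\tau_1)$ is attained at $\tau=\tau_0$. There it is
negative: by monotonicity and $L^1_{\mathrm{loc}}$ continuity,
\[
 \phi(\tau_0,\theta)-o(1)\le\phi\bigl(0,(1-\eta/2)\theta\bigr)\le\psi(\tau_0,\theta)+o(1)
\]
as $\tau_0\to0$, uniformly for $\theta\in[1,2]$. Letting $\eta\to0$ we obtain
$\phi\le\tilde\phi$, and by symmetry equality holds.
\end{proof}
For later use, note that as $\tau\uparrow\tau_*$,
\begin{equation}\label{eq:Phi:end}
 \Phi(\tau,1)=\max_{j\le-1}\Bigl(j(1-\tau\ln2)+\tau\ln\frac{e(1-2^j)}\tau\Bigr)
 \to\frac{1+\ln\ln2}{\ln2}.
\end{equation}

\section{Proof of the main result}\label{sec:proof}
We first explain informally where~\eqref{eq:HJ} comes from. Rank all numbers that
ever appear, from the smallest upwards. Let $e^{-U(r)}$ be the number of rank $r$,
and let $\nu=-1/U'$ be the density of these numbers on the logarithmic scale. The
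number of rank $r$ is deleted when the list has length about $r/2$. The
difference then created is exponential with rate about $\nu e^{U(r)}$, and has
rank about $r/2$. Since $\E\ln(1/W_m)=\gamma$, this suggests
\[
 U(r/2)\approx U(r)-\ln(-U'(r))+\gamma,
\]
which becomes~\eqref{eq:HJ} after rescaling. The heuristic presumes that $\nu$
varies slowly. The entropy inequality will show that this is true in most
places, and that the remaining places do not affect the limit.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof:main}
For $0<r\le n-1$ put $V(r)=\ln\mu_{\lceil r\rceil+1}$; this function is
non-increasing. With $w_j=\mu_je^{-u}$ and sums over $2\le j\le n$, define
\[
 R(u)=\sum_j(1-e^{-w_j}),\qquad
 \nu(u)=\sum_jw_je^{-w_j},\qquad
 \beta(u)=\frac1{\nu(u)}\sum_jw_j^2e^{-w_j}.
\]
Then
\begin{equation}\label{eq:nu}
 R'=-\nu,\qquad \nu'=(\beta-1)\nu,\qquad \nu\le R,\qquad\nu\beta\le2R.
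\end{equation}
Let $U:(0,n-1)\to\RR$ be the decreasing inverse of $R$, and set
$r_*=\exp((\ln n)^{1/3})$.

\begin{lemma}\label{lem:good}
There is an event $\cG_n$ of probability at least $1-\exp(-\frac12\ln^3n)$ on which
$V=0$ on $[n/2+3\ln^3n,\,n-1]$, and the following hold for all $r_*\le r\le n-2$.
\begin{enumerate}
\item[\rm(G1)] All $s\in[r/2,r]$ outside a set of measure $r^{0.95}$ satisfy
\[
 |V(s/2)-U(s)-\ln\nu(U(s))|\le r^{-0.05}.
\]
\item[\rm(G2)] $U(r)+0.8\ln r\le V(r/4)\le U(r/8)\le U(r)+C\ln r$, and $U(r)\le C\ln^2n$.
\item[\rm(G3)] If $r\le n/4$, then $1+\sum_{j\ge r}\mu_j\le r^3e^{U(r)}$.
\end{enumerate}
\end{lemma}

The next two lemmas are deterministic statements about outcomes in $\cG_n$.
Given a starting rank $N\le n$, define for each \emph{round} $k\ge0$
\begin{equation}\label{eq:scale}
\begin{gathered}
 L=\ln N,\qquad r_k=N2^{-k},\qquad b_k=\sum_{0\le i<k}\bigl(\ln(r_i/L)+\gamma\bigr),\\
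 \phi_k(\theta)=\frac{U(r_k\theta)-b_k}{L}.
\end{gathered}
\end{equation}
\begin{lemma}\label{lem:rough}
On $\cG_n$, for $r_*^8\le N\le n/2$ and $k=\floor{\tau_*L/2}$ we have
$U(r_k)-U(N)=b_k+O(L)$, with an absolute implicit constant.
\end{lemma}
\begin{lemma}\label{lem:ss}
Take $N=n$. Every sequence of outcomes $\omega_n\in\cG_n$, with $n\to\infty$ through
some infinite set, has a subsequence for which there is a solution $\phi$ such that
$\phi_{\floor{\tau L}}(\theta)\to\phi(\tau,\theta)$ whenever $0<\tau<\tau_*$ and
$\phi(\tau,\cdot)$ is continuous at $\theta$.
\end{lemma}

Assuming these lemmas, we claim that uniformly on $\cG_n$,
\begin{equation}\label{eq:Ustar}
 U(r_*)=F(n)+(c_*-1+o(1))\ln n .
\end{equation}
In Lemma~\ref{lem:rough} we have $b_k=F(N)-F(r_k)+O(L)$ and $r_k\le2\sqrt N$. Apply
that lemma repeatedly until the rank falls below $r_*^8$, and then use (G2). This
gives, for $r_*^8\le N\le n/2$,
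\begin{equation}\label{eq:tail}
 U(r_*)=U(N)+F(N)+O(\ln N)+O(\ln^2r_*).
\end{equation}
Now take any sequence $\omega_n\in\cG_n$, and pass to a subsequence as in
Lemma~\ref{lem:ss}. By Lemma~\ref{lem:unique} the limit is $\Phi$. Fix
$0<\tau<\tau_*$, and put $L=\ln n$, $k=\floor{\tau L}$ and $\ell=\ln r_k=L-k\ln2$. Then
$U(r_k)=b_k+L\Phi(\tau,1)+o(L)$ and
\[
 b_k+F(r_k)=F(n)+\frac{L-\ell}2+k\gamma+\frac{\ell\ln(L/\ell)}{\ln2}.
\]
Use~\eqref{eq:tail} with $r_k$ in place of $N$, and let first $n\to\infty$ and then
$\tau\uparrow\tau_*$. By~\eqref{eq:Phi:end} we obtain~\eqref{eq:Ustar} along the
subsequence. Since the original sequence was arbitrary, the claim follows.

It remains to compare $\ln\mu_2$ with $U(r_*)$. On $\cG_n$ we have
$\ln\mu_2\ge V(r_*/4)\ge U(r_*)$. For the other direction let
$\Lambda_m=1+\sum_{j>m}\mu_j$, which is the rate $\lambda_1$ at the start of step
$m$. Let $y$ be the smallest number in the list at that time, so that $\Lambda_my$
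is exponential with mean $1$. Suppose $m\ge3$, and put $m'=\floor{m/2}+1$. For
$m'<j\le m$ we have $z_j\ge y$. Since $\xi_i\ge y$ implies $\mu_i\le W_i/y$,
\eqref{eq:mono} gives $\mu_j\le\Lambda_m+\sum_{i\le m}W_i/y$. Hence
\[
 \frac{\Lambda_{m'}}{\Lambda_m}\le(m+1)\Bigl(1+\frac{\sum_{i\le m}W_i}{\Lambda_my}\Bigr),
\]
so $\E\ln(\Lambda_{m'}/\Lambda_m)\le C\ln m$. Iterating,
$\E\ln(\Lambda_2/\Lambda_m)\le C\ln^2m$. Take $m=\lceil r_*\rceil$. As
$\mu_2\le\Lambda_2$, Markov's inequality and (G3) show that
$\ln\mu_2\le U(r_*)+o(\ln n)$ with probability tending to $1$.

By~\eqref{eq:output} and~\eqref{eq:Ustar} this proves the convergence in
probability, and the lower bound on $\E\Delta_n$. The upper bound follows as well,
since $\mu_2\ge1$, so that the complement of $\cG_n$ contributes at most
$\exp(-\frac12\ln^3n)$ to $\E(1/\mu_2)$. \qed

\subsection{Proof of Lemma~\ref{lem:good}}
Let $T=\lceil\ln^3n\rceil$. We take $\cG_n$ to be the intersection of three events.

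The first is that all $W_j\le T$, and that at most $3T$ of the initial numbers are
at most $T$. This fails with probability at most $ne^{-T}$.

The second is that there are at most $T^2$ overshoots. Suppose that step $m$ is
immediately preceded by exactly $j\ge0$ consecutive overshoots, so that
$\mu_m=\mu_{m+j}$. At the start of step $m+j$, adjacent rates differed by at most
$\mu_m$, by the formula for $H$ and~\eqref{eq:mono}. So at the start of step $m$ we
have $\lambda_i\le(m+2j+1-i)\mu_m$. Given the earlier insertion positions, step $m$
is therefore an overshoot with probability
\[
 \prod_{i\le m-2}\frac{\lambda_i}{\lambda_i+\mu_m}\le\frac{2j+3}{m+2j+1}.
\]
For $m\ge4T$ and $j<T$ this is at most $\min\{1/2,3T/m\}$. Thus $T$ consecutive
overshoots occur among the steps $m\ge4T$ with probability at most $n2^{-T}$. Until
that happens, the number of overshoots among these steps is dominated by a sum of
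independent indicators with mean at most $3T\ln n$. By Chernoff's bound the second
event fails with probability at most $2n2^{-T}$.

The third is that for all $y=e^{-u}\le T$,
\begin{equation}\label{eq:conc}
 \Bigl|\sum_j1_{\{\xi_j\le y\}}-R(u)\Bigr|
 +\Bigl|\sum_j\mu_jy1_{\{\xi_j\ge y\}}-\nu(u)\Bigr|\le CT^2\sqrt{R(u)+1}.
\end{equation}
Here we use Freedman's inequality~\cite{Freedman} in the following form: if $X$ is a
sum of adapted terms in $[0,T]$, and $\bar X$ is the sum of their conditional means,
then
\[
 \Pr(|X-\bar X|\ge t,\ \bar X\le v)\le2\exp\bigl(-t^2/(2Tv+2Tt/3)\bigr).
\]
Apply this with $t=T^2\sqrt v$, for all integers $1\le v\le nT$ and all
$y=Te^{-i/n}$ with $0\le i\le n^3$. In the second sum omit the terms with
$\mu_jy>T$; they vanish on the first event and contribute $o(1)$ to $\nu(u)$. The
bound extends to intermediate $y$ by monotonicity, since $|R'|,|\nu'|\le Cn$. It
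extends to smaller $y$ since all rates are at most $2^n$. So the probability that
the first event holds and the third fails is at most $n^5e^{-T}$, and
$\Pr(\cG_n)\ge1-e^{-T/2}$.

Assume that $\cG_n$ holds. As long as $z_m>T$, each step deletes two initial numbers
and $\mu_{m-1}=1$. This is the case for $m\ge n/2+2T$, while $z_m\le T$ for
$m\le n/2$. The statement that $V=0$ follows, and from it $U(0.9n)\le C$. Also
$U(n-2)\ge-\ln\ln n$, as all rates are at least $1$.

Let $r_*/10\le m\le n/2$ and $u_m=-\ln z_m$. After step $m$ there are $m-O(1)$
numbers in the list that are at most $z_m$, and no such number has been deleted. Of
the $m-2$ numbers created later, only overshoots can exceed $z_m$. Hence
\eqref{eq:conc} yields
\begin{equation}\label{eq:um}
 |R(u_m)-2m|\le m^{2/3}\quad\text{and}\quad|z_mH_m(z_m)-\nu(u_m)|\le m^{2/3}.
\end{equation}
At most $m$ indices $j\ge m$ have $\xi_j<z_m$. So by~\eqref{eq:mono},
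\eqref{eq:nu} and~\eqref{eq:um},
\[
 1+\sum_{j\ge m}\mu_j\le(m+1)H_m(z_m)\le Cm^2e^{U(1.9m)}.
\]
This proves (G3). Since $R(u)\le m-2+e^{-u}\sum_{j\ge m}\mu_j$, it also gives
$U(m)\le U(1.9m)+3\ln m$. Together with the bounds on $U(0.9n)$ and $U(n-2)$, this
proves the last two inequalities in (G2).

Consequently the set of $s\in[r/2,r]$ with $\nu(U(s))<r^{0.9}$ has measure
$O(r^{0.9}\ln r)$. Discard these $s$, and also those for which
$m=\lceil s/2\rceil+2$ is an overshoot or exceeds $n/2$. Wherever $\nu\ge1$ we have
$\beta\le3\ln n$, and so $|(\ln\nu)'|\le3\ln n$. For a remaining $s$ it follows that
$\nu(u)=(1+O(r^{-0.1}))\nu(U(s))$ when $|u-U(s)|\le r^{-0.2}$. By the first part
of~\eqref{eq:um} this range contains $u_m$. As $V(s/2)=\ln H_m(z_m)$, the second part
gives (G1). For any such $s$ we get $V(r/4)\ge V(s/2)\ge U(r)+0.8\ln r$. Finally
$R(V(t))\ge(1-1/e)t$, so $V(t)\le U(t/2)$, which completes (G2). \qed

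\subsection{An entropy inequality}\label{sec:entropy}
In the rest of the paper $\cG_n$ holds. Fix $\tau_1<\tau_*$, let $N\le n$ satisfy
$N^{1-\tau_1\ln2}\ge r_*^2$, and use the notation~\eqref{eq:scale}. We consider rounds
$k_0\le k\le\tau_1L$, where $k_0$ is a sufficiently large constant. Note that
$\ln n\le L^3$. Call a quantity \emph{negligible} if it is $O(L^{-t})$ for every fixed $t$.

Define
\[
 \rho_k(\theta)=\frac{L\,\nu(U(r_k\theta))}{r_k}=-\frac1{\phi_k'(\theta)},\qquad
 \beta_k(\theta)=\beta(U(r_k\theta)),\qquad\sigma_k=\frac{\rho_k}{\beta_k}.
\]
For an expression in $x,\theta,\rho,\beta,\sigma$ we write $\int_k$ for its integral
in $\theta$, with $x=\phi_k(\theta)$, $\rho=\rho_k(\theta)$, and so on. Let $X_k$ be
the average of $\phi_k$ against a fixed smooth probability density on $(1,2)$. For a
large constant $j_0$ put
\[
 Q_k=\int_1^2\rho_k\,d\theta,\qquad\hQ_k=3+\sum_{|j|\le j_0}Q_{k+j},\qquad q_k=\ln\hQ_k.
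\]
By~\eqref{eq:nu} we have $\rho_k(\theta)\le L\theta$, so $\hQ_k\le CL$.

By (G2), on any fixed interval $[1/A,A]$ the functions $\phi_k-X_k$ and
$\phi_{k+1}-X_k$ are bounded. Conversely, a bound on either function confines $\theta$
to such an interval. Since $\rho_k(2^j\theta)=2^j\rho_{k-j}(\theta)$, for $j_0$ large
enough and $1\le i\le3$ we have
\begin{equation}\label{eq:mom}
 \int_{1/A}^A\frac{d\theta}{\rho_k}\le C,\qquad
 \int_{1/A}^A\rho_k\,d\theta\le C\hQ_k,\qquad
 \int_{1/A}^A|\ln\rho_k|^i\,d\theta\le Cq_k^i,
\end{equation}
the last by Jensen's inequality. The same bounds hold for $\rho_{k+1}$.

\begin{lemma}\label{lem:step}
Fix $B>0$ and a smooth compactly supported $\chi_0:\RR\to[0,1]$ equal to $1$ on
$[-B-3,B+3]$. Let $S_k=\int_k\chi_0(x-X_k)\ln\sigma$. If the constants $j_0,k_0$ are
large enough, there are numbers $D_k\ge0$ with the following properties. Let
$G(x,\theta)=\chi(x-X_k)\Gamma(\theta)$, where $\chi$ vanishes outside $[-B,B]$, and
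$\chi,\Gamma$ obey fixed $C^2$ bounds on compact sets. Then for each $\eps>0$ and all
large $n$,
\begin{align}
 \int_k\chi_0(x-X_k)|\ln\beta|^3&\le C,\label{eq:A}\\
 \int_{k+1}G-\int_kG&=\frac1L\int_kG_x\ln\rho+O(\hQ_k/L^2),\label{eq:B}\\
 S_{k+1}-S_k&\le-D_k+Cq_k^2/L,\label{eq:C}\\
 \int_{k+1}1_{\{|x-X_k|\le B\}}\ln^2\beta&\le\eps+C_\eps D_k,\label{eq:D}
\end{align}
and, if $\chi,\Gamma\ge0$,
\begin{multline}\label{eq:E}
 \int_{k+1}G\ln\sigma-\int_kG\ln\sigma
 \le\frac1L\Bigl(\int_kG_x\ln\rho\ln\sigma+\int_{k+1}(G_x-G_\theta\rho)\Bigr)\\
 +\eps\hQ_k/L+C_\eps(\hQ_k/L)^{1/2}D_k.
\end{multline}
\end{lemma}
\begin{proof}
\emph{A model of one round.} Let $A$ be a large constant and $W$ an exponential
variable of mean $1$. We write $\av{\cdot}$ for the expectation over $W$ integrated
over $\theta\in[1/A,A]$. Put
\[
 a=L\phi_k(\theta)+\ln\rho_k(\theta),\qquad Z=-\ln W-\gamma,\qquad Y=a+Z.
\]
Thus $Z$ is independent of $a$, has mean $0$, and has density $O(e^{-|z|})$.
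By~\eqref{eq:nu}, $da/d\theta=-L/\sigma_k$. So $a$ has density $\alpha/L$, where
$\alpha(a)=\sigma_k(\theta)$. Let $f/L$ be the density of $Y$, let $\bar\beta(z)$ be the
conditional mean of $W$ given $Y=z$, and set
\[
 \vartheta_0(z)=\frac1A+\frac1L\int_z^\infty\alpha,\qquad
 \vartheta_1(z)=\frac1A+\frac1L\int_z^\infty f,\qquad\theta'=\vartheta_1(Y).
\]
Note that $\theta=\vartheta_0(a)$. With $w=e^{a-\gamma-z}$ we have
\[
 \vartheta_1(z)=\frac1A+\int(1-e^{-w})\,d\theta,\quad
 f(z)=L\int we^{-w}d\theta,\quad
 (f\bar\beta)(z)=L\int w^2e^{-w}d\theta,
\]
and $f'=(\bar\beta-1)f$.

At $u=b_{k+1}+z$, the functions $R/r_{k+1}$, $L\nu/r_{k+1}$ and $L\nu\beta/r_{k+1}$ are
given by the same three integrals, taken over all $\theta$, with $a$ replaced by
$V(r_k\theta/2)+\gamma-b_{k+1}$. On $[1/A,A]$ this replacement has a negligible effect
for every $z$, by (G1). Suppose that $z/L-X_k$ lies in the support of $\chi_0$, and
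that $A$ is large enough. By (G2), the values $\theta<1/A$ contribute $1/A$ to the first
integral and nothing to the others, up to negligible errors. The values $\theta>A$
contribute negligibly by (G2) and (G3), since each integrand is at most $w$. So for
these $z$ the two triples of functions differ negligibly.

It follows that every integral $\int_{k+1}$ in the lemma, as well as
$\int_{k+1}\chi_0(x-X_k)|\ln\beta|^3$, can be computed with negligible error by using
$\av{\cdot}$ and substituting $(Y/L,\theta',f(Y),\bar\beta(Y))$ for $(x,\theta,\rho,\beta)$.
To justify this for the logarithms, note that $f/(AL)\le\bar\beta\le CL/f$, the first
inequality by Cauchy--Schwarz. This deals with the set where $f\ge L^{-t}$. On its
complement both integrals are $O(L^{C-t/2})$, by these bounds and by
$e^{-C\ln^2n}\le e^{-u}\le\beta(u)\le2R(u)/\nu(u)$. Here $t$ is arbitrary.

By Jensen's inequality $\av{\bar\beta(Y)+\bar\beta(Y)^{-1/2}}\le\av{W+W^{-1/2}}\le C$.
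Since $B$ is arbitrary, $|\ln\beta_k|^3$ has bounded integral over any fixed compact
subinterval of $(0,\infty)$ once $k_0$ is large. This gives~\eqref{eq:A}, and shows that the last
bound in~\eqref{eq:mom} also holds for $\sigma$. The comparison above also gives
\begin{equation}\label{eq:L2}
 \|f\|_2^2\le CL\hQ_k.
\end{equation}
Indeed, $f\le CL$, everywhere $f$ exceeds $L\nu/r_{k+1}$ at most negligibly, and by (G1)
all but a negligible part of its mass lies within distance $CL$ of $LX_k$.

\smallskip
\emph{The entropy identity.} Given $Y=z$, the law of $W$ has density $\alpha(a)/f(z)$
with respect to the exponential law of mean $1$. Let $I(z)$ be its relative entropy with
respect to that law, and $d(z)\ge0$ its relative entropy with respect to the exponential
law of mean $\bar\beta(z)$. Writing $h(t)=t-1-\ln t$, we have
\[
 I(z)=\av{\ln\alpha(a)\mid Y=z}-\ln f(z)=d(z)+h(\bar\beta(z)).
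\]
Hence $\ln(f/\bar\beta)=\av{\ln\alpha(a)\mid Y}+1-\bar\beta-d$. As
$f'=(\bar\beta-1)f$, integration by parts gives, for compactly supported $g\in C^1$,
\begin{equation}\label{eq:H}
 \av{g(Y)\ln(f/\bar\beta)(Y)}=\av{g(Y)\ln\alpha(a)}+\av{g'(Y)}-\av{g(Y)d(Y)}.
\end{equation}
Write $\bar\chi(z)=\chi(z/L-X_k)$, define $\bar\chi_0$ likewise, and set
$D_k=\av{\bar\chi_0(Y)d(Y)}$.

We next show that $d$ controls $I$ on average. Recall that the mean of a function under
one law is at most the relative entropy with respect to a second law, plus the logarithm
of its exponential moment under that law. For $0<\eta\le1/8$ this gives
$\eta\av{\ln(W/\bar\beta)+\gamma\mid Y}\le d+C\eta^2$, and so
\[
 I\le\av{W-1+Z\mid Y}+2d/\eta+C\eta.
\]
Let $v>0$ be a function such that $\ln v$ is $\eta$-Lipschitz. For $L\ge1/\eta$, the
values of $\bar\chi_0v$ at $Y$ and at $a$ differ by at most $C\eta v(a)e^{|Z|/4}$. Since
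$W-1+Z$ has mean zero and is independent of $a$, and $\av{v(a)}\le C\av{v(Y)}$, we obtain
\begin{equation}\label{eq:coerc}
 \av{(\bar\chi_0vI)(Y)}\le C\eta\av{v(Y)}+2\eta^{-1}\|v\|_\infty D_k,
\end{equation}
with $C$ independent of $\eta$. Taking $v=1$, using
$\ln^2t\le\eps t^{-1/2}+C_\eps h(t)$, and then choosing $\eta$ small, we
deduce~\eqref{eq:D}.

\smallskip
\emph{The change of rank.} Let $K(z)=e^{-|z|/8}/16$, $M=f*K$ and $\hM=M*K$. The
logarithms of $\alpha*K$, $M$ and $\hM$ are $\frac18$-Lipschitz. Hence
$f\le C\alpha*K$, $\alpha*K\le CM$ and $M\le C\hM\le CL$. By~\eqref{eq:L2}, both
$\av{M(a)}$ and $\av{\hM(Y)}$ are at most $C\hQ_k$. The tail bound for $Z$ gives
\begin{equation}\label{eq:cross}
 \av{e^{|Z|/8}1_{\{z\text{ lies between }a\text{ and }Y\}}}\le CM(z)/L.
\end{equation}
In particular $|\vartheta_1-\vartheta_0|\le CM/L$. So for $z$ between $a$ and $Y$,
endpoints included,
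\begin{equation}\label{eq:rank}
 |\theta'-\vartheta_0(z)|\le Ce^{|Z|/8}M(z)/L.
\end{equation}
Put $\Gamma^\circ=\Gamma(\theta')-\Gamma(\theta)$. We claim that
$|\av{\Gamma^\circ1_{\{a>z\}}}|\le CM(z)^2/L^2$. Subtracting a constant from $\Gamma$, we may
assume that $\Gamma(\vartheta_0(z))=0$. Now
\[
 \av{\Gamma^\circ1_{\{a>z\}}}=\int_{\vartheta_0(z)}^{\vartheta_1(z)}\Gamma
 +\av{\Gamma(\theta')(1_{\{a>z\}}-1_{\{Y>z\}})},
\]
and the claim follows from~\eqref{eq:cross} and~\eqref{eq:rank}. Integrating in $z$, for
compactly supported $g\in C^1$ we get
\begin{equation}\label{eq:cancel}
 |\av{\Gamma^\circ g(a)}|\le CL^{-2}\int|g'|M^2.
\end{equation}
By~\eqref{eq:rank} with $z=a$, replacing $\bar\chi(Y)$ by $\bar\chi(a)$ in
$\av{\bar\chi(Y)\Gamma^\circ}$ costs $O(\hQ_k/L^2)$. So~\eqref{eq:cancel} and~\eqref{eq:L2} give
\begin{equation}\label{eq:err0}
 \av{\bar\chi(Y)\Gamma^\circ}=O(\hQ_k/L^2).
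\end{equation}
We also need the estimate
\begin{equation}\label{eq:err1}
 |\av{\bar\chi(Y)\Gamma^\circ\ln\alpha(a)}|\le\eps\hQ_k/L+C_\eps(\hQ_k/L)^{1/2}D_k.
\end{equation}
Here replacing $\bar\chi(Y)$ by $\bar\chi(a)$ costs at most
$CL^{-2}\av{M(a)|\ln\alpha(a)|}$. By Cauchy--Schwarz this is
$O(L^{-2}(L\hQ_k)^{1/2}\ln L)=o(\hQ_k/L)$. Split $\ln\alpha=\ln M+\ln(\alpha/M)$, and let
$J=\{z:|z/L-X_k|\le B+1\}$. By~\eqref{eq:cancel}, the first part contributes at most
$CL^{-2}\int_JM|M'|+o(\hQ_k/L)$. By~\eqref{eq:rank} and the independence of $a$ and $Z$, the
second contributes at most
\[
 CL^{-1}\av{|\bar\chi(a)|M(a)|\ln(\alpha/M)(a)|\,1_{\{|Z|\le1\}}}.
\]
In this expression use
\[
 \Bigl|\ln\frac{\alpha(a)}{M(a)}\Bigr|\le\Bigl|\ln\frac{\alpha(a)}{f(Y)}\Bigr|
 +\Bigl|\ln\frac{f(Y)}{M(Y)}\Bigr|+\Bigl|\ln\frac{M(Y)}{M(a)}\Bigr|.
\]
By Pinsker's inequality, the first term has conditional mean at most $I+\sqrt{2I}$ given
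$Y$. Since $f\le CM$, we have $f|\ln(f/M)|\le C|f-M|$, and the other two terms contribute
at most $CL^{-2}\int_JM(|f-M|+|M'|)$. Now $|f-M|+|M'|\le C|f'|*K$, and
$|f'|=f|\bar\beta-1|\le Cf(I+\sqrt I)$. The part of the convolution coming from outside
$\{\bar\chi_0=1\}$ is negligible on $J$. Altogether, the left side of~\eqref{eq:err1} is at most
\[
 \frac CL\av{(\bar\chi_0\hM(I+\sqrt I))(Y)}+o(\hQ_k/L)
 \le\frac{\eps\hQ_k}{2L}+\frac{C_\eps}L\av{(\bar\chi_0\hM I)(Y)}.
\]
Apply~\eqref{eq:coerc} with $v=(\hM^2*e^{-2\eta|\cdot|})^{1/2}$. We have $\hM\le Cv$,
$\|v\|_\infty\le\|f\|_2$ and $\|v\|_2\le\eta^{-1/2}\|f\|_2$. So by~\eqref{eq:L2},
\[
 \av{(\bar\chi_0\hM I)(Y)}\le C\eta^{1/2}\hQ_k+C\eta^{-1}(L\hQ_k)^{1/2}D_k.
\]
Choosing $\eta$ small in terms of $\eps$ proves~\eqref{eq:err1}.

\smallskip
\emph{Conclusion.} Since $Z$ has mean zero, Taylor's theorem gives, for each $\theta$,
\begin{equation}\label{eq:taylor}
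 \E\bar\chi(Y)=\chi(\phi_k-X_k)+L^{-1}\chi'(\phi_k-X_k)\ln\rho_k+O\bigl(L^{-2}(1+\ln^2\rho_k)\bigr).
\end{equation}
With~\eqref{eq:mom} and~\eqref{eq:err0} this proves~\eqref{eq:B}. Applying~\eqref{eq:B} with
$B$ large and $\chi$ linear on a long interval, we see that
\begin{equation}\label{eq:drift}
 \Bigl|\int\G_k\Bigr|\le Cq_k/L,
\end{equation}
where $\G_k=\Gamma\cdot(\phi_{k+1}-\phi_k)$ and $\Gamma$ is any fixed smooth function with
compact support in $(0,\infty)$.

Next take $g=\bar\chi_0$ in~\eqref{eq:H}. Recalling that $\alpha(a)=\sigma_k(\theta)$, and
using~\eqref{eq:taylor} for $\chi_0$, we obtain~\eqref{eq:C}. Finally take
$g=\bar\chi\cdot\Gamma(\vartheta_1)\ge0$, for which $g'=(G_x-G_\theta f)/L$. Drop the last term
of~\eqref{eq:H}, and estimate the first by~\eqref{eq:err1} and~\eqref{eq:taylor}. The remainder
in~\eqref{eq:taylor} contributes $O(q_k^3/L^2)=o(1/L)$, and~\eqref{eq:E} follows.
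\end{proof}

\subsection{Proof of Lemma~\ref{lem:rough}}\label{sec:rough}
We stay in the setting of Section~\ref{sec:entropy}. Put
$\zeta_k=\min\{k,\tau_1L+1-k\}/L$. We shall show that
\begin{equation}\label{eq:apriori}
 \sum_{k_0\le k\le\tau_1L}\zeta_k\hQ_k\le CL .
\end{equation}
Choose $B$ and $\chi\ge0$ so that $\chi(\phi_{k+1}-X_k)=1$ on $[1,2]$ for all $k$, and let
$G=\chi(x-X_k)\theta$. Then $\int_{k+1}G_\theta\rho\ge Q_{k+1}$. Define
\[
 P_k=\int_k\chi(x-X_k)\,\theta\ln\sigma+C'_\eps S_k,
\]
where $C'_\eps$ is an upper bound for the coefficient of $D_k$ in~\eqref{eq:E}. Note that
$|P_k|,|P_{k+1}|\le C_\eps q_k$. By~\eqref{eq:drift} we have $|X_{k+1}-X_k|\le Cq_k/L$. So
replacing $X_k$ by $X_{k+1}$ in an integral $\int_{k+1}\chi(x-X_k)\Gamma\ln\sigma$ costs
$O(q_k^2/L)$; for $S_{k+1}$ this cost is included in the last term of~\eqref{eq:C}.
Combining~\eqref{eq:C} and~\eqref{eq:E}, we find that
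\[
 L(P_{k+1}-P_k)\le-Q_{k+1}+\eps\hQ_k+C_\eps q_k^2\le-Q_{k+1}+2\eps\hQ_k+C_\eps .
\]
Multiply by $\zeta_k$ and sum by parts. Using
\begin{equation}\label{eq:young}
 q_k\le t\zeta_k\hQ_k+\ln\bigl(1/(t\zeta_k)\bigr)\qquad(t>0)
\end{equation}
with $t$ small in terms of $\eps$, we get
\[
 \sum_k\zeta_kQ_{k+1}\le2\eps\sum_k\zeta_k\hQ_k+C_\eps\sum_kq_k
 \le3\eps\sum_k\zeta_k\hQ_k+C_\eps L.
\]
On the other hand $Q_k\le2L$ and $|\zeta_{k+1}-\zeta_k|\le1/L$, so
\[
 \sum_k\zeta_k\hQ_k\le(2j_0+1)\sum_k\zeta_kQ_{k+1}+CL.
\]
As $j_0$ does not depend on $\eps$, we obtain~\eqref{eq:apriori}. The last display shows
that it then holds for every fixed $j_0$.

By~\eqref{eq:apriori} and~\eqref{eq:young}, for $0<t\le\tau_*$ the sum of $q_k$ over at most
$tL$ consecutive rounds is $O(Lt\ln(2/t))$. So for each fixed smooth $\Gamma$ with compact
support in $(0,\infty)$, \eqref{eq:drift} gives
\begin{equation}\label{eq:equi}
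 \Bigl|\int\Gamma\,(\phi_k-\phi_{k'})\,d\theta\Bigr|\le Ct\ln(2/t)
 \qquad\text{if }|k-k'|\le tL.
\end{equation}
In particular $X_k-X_{k_0}=O(1)$. By (G2), $\phi_k(1)=X_k+O(1)$ and, for $N\le n/2$,
$X_{k_0}=U(N)/L+O(1)$. Taking $\tau_1=3\tau_*/4$ proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:ss}}
Now $N=n$ and $L=\ln n$, so the preceding estimates hold for every fixed $\tau_1<\tau_*$.

We begin with the initial values. We claim that for each fixed $j\ge0$, both $V(r)$ and
$U(r)$ equal $(j+o(1))L$ when $r/n$ lies in a compact subset of $(2^{-j-1},2^{-j})$. For $V$
and $j=0$ this is part of Lemma~\ref{lem:good}. The statement for $V$ implies that for $U$, by
the definition of $R$ and monotonicity. Also $\nu\le n$, and (G2) shows that
$\nu(U(s))\ge n/L^2$ for all $s$ in the relevant range outside a set of measure $O(n/L)$. So
by (G1) and monotonicity, the statement for $U$ implies that for $V$ with $j+1$ in place of
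$j$. This proves the claim. Since $b_k=(k+o(1))L$ for fixed $k$, we have
\begin{equation}\label{eq:init}
 \phi_k(\theta)\to\floor{\log_2(1/\theta)}\quad\text{for fixed $k$ and almost all $\theta<2^k$.}
\end{equation}

By~\eqref{eq:equi}, \eqref{eq:init} and (G2), the monotone functions $\phi_k$ are bounded on
compact sets, uniformly in $k_0\le k\le\tau_1L$. By Helly's selection theorem and a diagonal
argument, there is a subsequence along which $\phi_{\floor{\tau L}}$ converges in
$L^1_{\mathrm{loc}}$ for all rational $\tau\in(0,\tau_*)$. By~\eqref{eq:equi} and monotonicity
it converges for all $\tau$, locally uniformly, and the limit is continuous into
$L^1_{\mathrm{loc}}$ and attains the initial values in~\eqref{eq:init}. Let $\phi$ be its
left-continuous version; monotonicity gives convergence at the points where
$\phi(\tau,\cdot)$ is continuous. From
$\phi_k(\theta/2)=\phi_{k+1}(\theta)+(b_{k+1}-b_k)/L$ we obtain the rest of (S1).

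Fix a compact subinterval of $(0,\tau_*)$, and let $k/L$ range over it.
By~\eqref{eq:apriori} we have $\sum_k\hQ_k\le CL$. Moreover there is an earlier round $k'$,
with $k'/L$ bounded away from $0$, at which $\hQ_{k'}\le C$. Take $B$ large and
sum~\eqref{eq:C} from $k'$ onwards. Since $S_k\ge\int_1^2\ln^+\rho_k\,d\theta-C$
by~\eqref{eq:mom} and~\eqref{eq:A}, we find that
\[
 \sum_kD_k\le C\qquad\text{and}\qquad\max_k\int_1^2\ln^+\rho_k\,d\theta\le C.
\]
The second bound gives $Q_k\le\sqrt L+CL/\ln L=o(L)$. So the last term of~\eqref{eq:E} sums
to $o(1)$. By~\eqref{eq:D}, $\ln\beta_k(\theta)$ tends to zero in mean square over $k$ and
over $\theta$ in any compact set.

Write $\iint=L^{-1}\sum_k\int_k$, with $\tau=k/L$. Let $G=\chi(x)\Gamma(\tau,\theta)$ be smooth,
where $\Gamma$ has compact support in $(0,\tau_*)\times(0,\infty)$. The function $\chi$ need not
have compact support, because $\phi_k$ is bounded on the support of $\Gamma$.
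Summing~\eqref{eq:B} over $k$, and separately using $\phi_k'=-1/\rho_k$, we get
\begin{equation}\label{eq:weak}
 \iint(G_\tau+G_x\ln\rho)=o(1),\qquad\iint(G_\theta-G_x/\rho)=0.
\end{equation}
If $\chi,\Gamma\ge0$, then summing~\eqref{eq:E} and letting $\eps\to0$ gives
\begin{equation}\label{eq:weak:ent}
 \iint\bigl((G_\tau+G_x\ln\rho)\ln\rho+G_x-G_\theta\rho\bigr)\ge-o(1).
\end{equation}

To prove (S2), take $G=x\Gamma$ with $\Gamma\ge0$ in~\eqref{eq:weak}. For a constant $p>0$,
\[
 \iint(-\Gamma_\tau+\Gamma_\theta/p)\,x=\iint\Gamma\Bigl(\ln\rho+\frac1{p\rho}\Bigr)+o(1)
 \ge(1-\ln p)\iint\Gamma+o(1).
\]
Letting $n\to\infty$ yields (S2).

For (S3) we adapt the argument of~\cite{DOW}. Suppose that (S3) fails for $\psi$ at
$(\tau_0,\theta_0)$. Adding a constant and a quartic term to $\psi$, we may assume that the local
maximum is strict and equal to $0$. On a small neighbourhood of this point the functions
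$p=-\psi_\theta$ and $\delta=\psi_\tau+\ln p$ are smooth and bounded below by some
$\delta_0>0$. Let $\Gamma_0\ge0$ be smooth, supported in this neighbourhood, and equal to $1$
near $(\tau_0,\theta_0)$. There is an $\eta>0$ such that, for large $n$,
\[
 \phi_k-\psi\le-2\eta\ \text{ on the support of }\nabla\Gamma_0,
\]
while $\phi_k-\psi\ge-\eta$ on some fixed rectangle in $\{\Gamma_0=1\}$ just to the left of
$(\tau_0,\theta_0)$. Both statements follow by comparing the monotone function $\phi_k$ with its
averages over short intervals, which converge locally uniformly.

For a constant $\kappa>0$ put $G=\Gamma_0e^{\kappa(x-\psi)}$. To~\eqref{eq:weak:ent} add the
first identity in~\eqref{eq:weak} for the function $(\ln p+\delta/2)G$, and the second for the
function $(1+\delta/2)G/p$. With $s=\ln(p\rho)$, the terms in which the exponential is
differentiated sum to $\kappa G$ times
\begin{align*}
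 &(s-\delta)(s+\delta/2)+1-e^s+(1+\delta/2)(1-e^{-s})\\
 &\qquad=(s^2+2-2\cosh s)-\frac\delta2(e^{-s}-1+s)-\frac{\delta^2}2\le-\frac{\delta_0^2}2 .
\end{align*}
The terms in which $p$ or $\delta$ is differentiated are at most $CG$. Those in which
$\Gamma_0$ is differentiated contribute at most $Ce^{-2\eta\kappa}$, by~\eqref{eq:mom}
and~\eqref{eq:apriori}. These constants do not depend on $\kappa$. So for each fixed $\kappa$,
\[
 (\kappa\delta_0^2/2-C)\iint G\le Ce^{-2\eta\kappa}+o(1).
\]
But the rectangle shows that $\iint G\ge ce^{-\eta\kappa}$, which is a contradiction when
$\kappa$ is large. Hence (S3) holds and $\phi$ is a solution. This completes the proof of
Lemma~\ref{lem:ss}, and with it the proof of Theorem~\ref{thm:main}. \qed

\end{document}
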